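\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\ii}{\mathbf i}
\newcommand{\jj}{\mathbf j}
\newcommand{\ep}{\varepsilon}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Id}{\operatorname{Id}}

\title{An expansion for the finite-horizon values\\ of a stochastic game}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1976, Truman Bewley and Elon Kohlberg proved that the $N$-stage value of a finite zero-sum stochastic game is a sum of fractional powers of $N$, up to an error of order $\log N$. We reduce the error to $o(1)$. With $n$ states, the value is a finite sum of rational powers of $N$, $\log N$, $\log\log N,\dots$, plus a periodic sequence, plus a term that tends to $0$. The logarithm is iterated at most $n-1$ times, and this bound is attained for every $n$. Each term of the sum is given by a determinant formula, which extends the formula of Attia and Oliu-Barton for the leading term.
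\end{abstract}

\paragraph{Significance Statement.}
Backward induction is the basic method for solving a dynamic game. With a single decision-maker, its output is eventually a linear function of the horizon plus a periodic correction. With two players who move simultaneously, the best description available for fifty years has left an unbounded error. This paper removes that error for all finite zero-sum stochastic games. It shows that each additional state can create one more iterated logarithm, and it computes all the unbounded terms.

\section{Introduction}
\subsection{Motivation}
In a stochastic game \cite{shapley}, two opponents repeatedly choose actions which determine a reward and the law of the next state. Let $V_N$ be the value of the game that lasts $N$ stages, the payoff being the sum of the rewards. The sequence $(V_N)$ is obtained by iterating one explicit operator, a procedure known as value iteration. How does it behave as $N$ grows?

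For Markov decision problems the answer is classical: $V_N=Nv+\beta_N+o(1)$, where $(\beta_N)$ is periodic \cite{brown,SF}. Simultaneous moves make the question harder. Bewley and Kohlberg proved that $V_N/N$ converges \cite{BK1}, and then that
\begin{equation}\label{BK}
V_N=\sum_{j=1}^M c_jN^{j/M}+O(\log N)
\end{equation}
for some integer $M$ and some vectors $c_j$ \cite{BK2}. To our knowledge, this estimate has not been improved for general games. It does not say whether the remainder divided by $\log N$ converges, which slower terms can occur, or whether the bounded part is asymptotically periodic.

We answer these three questions. To obtain a formula for the terms, we use the idea of Attia and Oliu-Barton \cite{AOB}, who use Cramer's rule to turn the discounted value at one initial state into the root of a single equation. We apply it to auxiliary discounted games whose discount rate depends on the horizon and whose rewards encode the terms already found. Each such game yields the next term.

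\subsection{Outline of the paper}
Section~\ref{context} gives the background and states three theorems. The expansion is established in Sections~\ref{powers}, \ref{logs} and~\ref{periodic}, which deal in turn with the powers of $N$, the logarithms and the periodic term. Section~\ref{formula} proves the formula for the terms, and Section~\ref{example} shows that the number of logarithms is optimal. Section~\ref{algo} derives an algorithm, and Section~\ref{remarks} discusses extensions.

\section{Context and main results}\label{context}
We first collect the standard facts that we use (Sections~\ref{prelim} and~\ref{games}). Earlier work is reviewed in Section~\ref{art}, and the results are stated in Section~\ref{main}.

\paragraph{Notation.} The norm is the sup norm, and $\val$ is the value of a matrix game. We set $\ell_0(t)=t$ and $\ell_{r+1}(t)=\log \ell_r(t)$. A \emph{scale} is a function $\ell_r^{\,a}$ with $a\in(0,1]$ rational. Scales are totally ordered by their growth. Two functions have the \emph{same order} if each is $O$ of the other. ``Bounded'' and ``integrable'' refer to a neighborhood of $+\infty$.

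\subsection{Preliminaries on germs and nonexpansive maps}\label{prelim}
\paragraph{Germs.} Facts $(i)$ and $(ii)$ can be found in \cite{BPR}, and $(iii)$ in \cite{ros1}.
\begin{itemize}
\item[$(i)$] Over a real closed field, a set or function defined from semi-algebraic ones by a first-order formula is semi-algebraic (Tarski--Seidenberg). The graph of a semi-algebraic function lies in the zero set of a nonzero polynomial. In a semi-algebraic family of functions, the degree of this polynomial can be bounded independently of the parameter.
\item[$(ii)$] The germs at $+\infty$ of semi-algebraic functions of $t$ form a real closed field $\K$. Each $x\in\K$ has a Puiseux expansion in decreasing powers of $t$, with exponents in $\Z/M$ for some $M$.
\item[$(iii)$] The germs $f(\ell_0,\dots,\ell_r)$, with $f$ semi-algebraic and $r$ arbitrary, form a real closed field $\F$ which is stable under differentiation. Each nonzero element of $\F$ is eventually monotone, and is equivalent to a real multiple of a monomial $\ell_0^{a_0}\cdots\ell_r^{a_r}$ with rational exponents.
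\end{itemize}
We write $\K_M$ for the subfield of $\K$ of germs with exponents in $\Z/M$. The leading exponent of $x\in\K$ is $\ord x$, with $\ord 0=-\infty$. For a vector, $\ord$ is the maximum over the coordinates.

We often use the following consequences of $(iii)$. A bounded germ converges, and its derivative is integrable. A germ is integrable if and only if its values at the integers are summable. If $f\in\F$ is $O(t)$, then $f'$ is bounded and $f''$ is integrable, so that $f(N+s)-f(N)-sf'(N)$ is summable for each $s\ge0$.

\paragraph{Periodic points.} The next result is due to Weller, Martus and others; see \cite[Chapter 4]{LN}.
\begin{itemize}
\item[$(iv)$] There is an integer $p=p(n)$ with the following property. If $D\subset\R^n$ is compact and $f:D\to D$ is nonexpansive, then $(f^{pm}(x))_m$ converges for all $x\in D$.
\end{itemize}
If moreover $f(D)=D$, then $f$ is an isometry, as is any nonexpansive map of a compact metric space onto itself. In that case $(iv)$ gives $f^p=\Id$ on $D$.

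\paragraph{Operators.} In this paper an \emph{operator} is a semi-algebraic nonexpansive map $\Psi:\R^n\to\R^n$, and $A:=\Id-\Psi$. For $T>0$ and $b\in\R^n$, let $R_T(b)$ be the solution $y$ of
\[ y+TA(y)=b. \]
It is the fixed point of the contraction $y\mapsto (b+T\Psi(y))/(1+T)$. The \emph{resolvent} $R_T(b)$ is nonexpansive in $b$ and semi-algebraic in $(T,b)$. Since $b=R_T(b+TA(b))$, we have
\begin{equation}\label{move}
\|R_T(b)-b\|\le T\|A(b)\|.
\end{equation}

\begin{definition}
A \emph{quasi-orbit} of $\Psi$ is a germ $w\in\F^n$ such that $w=O(t)$ and $w'+A(w)$ is integrable.
\end{definition}
If $w$ is a quasi-orbit, then $\Psi(w(N))-w(N+1)$ is summable. By nonexpansiveness,
\begin{equation}\label{bounded}
\Psi^N(u)=w(N)+O(1)\qquad\forall u\in\R^n.
\end{equation}

\subsection{Stochastic games}\label{games}
\paragraph{The finite-horizon values.} A stochastic game has $n$ states, finite action sets $I$ and $J$, rewards $g(k,i,j)$ and transition probabilities $q(k'\,|\,k,i,j)$. States and past actions are observed, and Player~1 maximizes. The \emph{Shapley operator} is
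\[ \Psi(u)^k=\val\Big(g(k,i,j)+\sum\nolimits_{k'}q(k'\,|\,k,i,j)\,u^{k'}\Big)_{i,j}. \]
It is an operator in the above sense, and it commutes with the addition of constant vectors. The vector of values of the $N$-stage game is $V_N=\Psi^N(0)$.

\paragraph{The auxiliary discounted games.} By Shapley's theorem \cite{shapley}, $R_T(b)$ is the vector of normalized values of the game with discount rate $1/(1+T)$ and rewards $b^k+Tg(k,i,j)$.

A pair $(\ii,\jj)\in I^n\times J^n$ of pure stationary strategies induces a transition matrix $Q(\ii,\jj)$ and a reward vector $g(\ii,\jj)$. Let $d^0(\ii,\jj)$ be the determinant of $(1+T)\Id-TQ(\ii,\jj)$. Let $d^k(\ii,\jj)$ be this determinant after the $k$-th column has been replaced by $b+Tg(\ii,\jj)$. Set
\[ W^k_{T,b}(z):=\big(d^k(\ii,\jj)-z\,d^0(\ii,\jj)\big)_{\ii,\jj},\qquad d:=\min(|I|,|J|)^n. \]
Up to the factor $(1+T)^n$, this is the matrix of \cite{AOB} for the auxiliary game. Hence $(v)$ below is Theorem~1 and Lemma~3.3 of that paper. Fact $(vi)$ is due to Shapley and Snow \cite{SS}.
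\begin{itemize}
\item[$(v)$] The number $\val W^k_{T,b}(z)$ has the sign of $R_T(b)^k-z$.
\item[$(vi)$] Every matrix has a square submatrix whose sum of cofactors is nonzero, and whose determinant divided by this sum is the value of the matrix.
\end{itemize}

\subsection{State of the art}\label{art}
\paragraph{The leading term.} The limit $v$ of $V_N/N$ is also the limit of the discounted values \cite{BK1} and the uniform value \cite{MN}. Bolte, Gaubert and Vigeral \cite{BGV} proved its existence for definable operators, with a polynomial rate in the semi-algebraic case. Ziliotto \cite{zil} obtained a general Tauberian theorem linking the two limits.

\paragraph{Bounded remainders.} Kohlberg \cite{koh} showed that a piecewise affine nonexpansive map has an invariant half-line. Thus $V_N-Nv$ is bounded for Markov decision problems and for games with perfect information. The same holds under ergodicity conditions \cite{AGH}. In these cases $(iv)$ accounts for the periodic behavior.

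\paragraph{General games.} The closest result to ours is \eqref{BK}. Bewley and Kohlberg obtain it from a Puiseux series that solves the recursion approximately, and they show that a logarithmic term can occur. Our quasi-orbits follow their method.

\paragraph{The determinant formula.} The formula of \cite{AOB} has led to algorithms and degree bounds \cite{OB}, to results on games with several discount rates \cite{ACSS}, and to the computation of near-optimal strategies in recursive games \cite{mil}. These works concern discounted values and their limits.

\subsection{Main results}\label{main}
Consider a stochastic game with $n$ states.

\paragraph{Theorem 1 (An expansion for the finite-horizon values).}
\emph{There is a finite sum $E=\sum_j c_j\,\ell_{r_j}^{\,a_j}$, with $c_j\in\R^n$, $r_j\in\{0,\dots,n-1\}$ and $a_j\in(0,1]$ rational, and there is a sequence $(\beta_N)$ of period $p(n)$, such that
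\[ V_N=E(N)+\beta_N+o(1). \]
Moreover, $a_j=1$ whenever $r_j=n-1$.}

\medskip
The sum $E$ is unique. We list its nonzero terms by decreasing order of growth.

\paragraph{Theorem 2 (A formula for the terms).}
\emph{Let $\mu=\ell_r^{\,a}$ be a scale and let $c\in\R^n$ be its coefficient in $E$, possibly zero. Let $H$ be the sum of the terms of $E$ that grow faster than $\mu$.}
\begin{itemize}
\item[(a)] \emph{Set $T=\mu/\mu'$ and $b=H-TH'$. For each state $k$, $c^k$ is the unique real number such that, for every real $z\ne c^k$,
\[ \val W^k_{T(t),b(t)}\big(H^k(t)+z\mu(t)\big) \]
has the sign of $c^k-z$ for all large $t$.}
\item[(b)] \emph{If $c\neq0$ and the exponents of $H$ lie in $\Z/M$, then $a\in\Z/(Ms)$ for some integer $1\le s\le d$.}
\end{itemize}

\paragraph{Theorem 3 (Optimality of the number of logarithms).}
\emph{For each $n\ge2$ there is a game with $n$ states, integer rewards and deterministic transitions such that, at some state $k$,
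\[ V_N^k=N+2\sum_{r=1}^{n-2}\ell_r(N)+\ell_{n-1}(N)+O(1). \]}

\paragraph{Comments}
\begin{enumerate}
\item Theorem 1 shows that the remainder in \eqref{BK}, divided by $\log N$, converges. It also shows that $V_{N+p}-V_N\to pv$.
\item By Theorem 3, powers of $N$ and of $\log N$ do not suffice: three states already produce $\log\log N$. Fractional powers of logarithms occur too (Section~\ref{remarks}).
\item For $\mu=t$ we have $H=0$, and Theorem 2(a) is in essence the formula of \cite{AOB} for $v$. Part (b) leaves finitely many candidates for each new term, which gives an algorithm with a stopping rule.
\item Theorems 1 and 2 rest on the same auxiliary games. Theorem 2 uses the determinants explicitly. Theorem 1 uses only that the resolvent is semi-algebraic and nonexpansive, because its proof meets operators that need not come from finite games.
\end{enumerate}

\section{The powers of $N$}\label{powers}
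Let $\Psi$ be an arbitrary operator. A \emph{Puiseux polynomial} is a finite sum of terms $ct^a$, with $c\in\R^n$ and $a\in(0,1]$ rational. This section proves the following statement.

\begin{proposition}\label{puiseux}
There is a Puiseux polynomial $P$ such that $R_t(P-tP')-P$ is bounded.
\end{proposition}

This is a version of \eqref{BK} for all operators, and we need it in this generality. The terms of $P$ are found one at a time. The difficulty is that the denominators of their exponents could grow forever. The next lemma excludes this. Its use of a polynomial of least degree is borrowed from Kaplansky's theory of pseudo-convergent sequences \cite{kap}.

\begin{lemma}\label{ramif}
Let $a_0>a_1>\cdots$ be rational, and let $B_j=\{x\in\K^m:\ord(x-x_j)\le a_j\}$ be nested balls. Let $f:\K^m\to\K$ be semi-algebraic, with $\ord f\le a_j$ on $B_j$ for all large $j$. Then there exist $M$ and $j_1$ with the following property. If $j\ge j_1$, $M$ divides $M'$, and $B_j$ meets $\K_{M'}^m$, then $\ord f(x)<a_j$ for some $x\in B_j\cap\K_{M'}^m$.
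\end{lemma}
\begin{proof}
We argue by induction on $m$. Call $Q\in\K[X_1,\dots,X_m]$ \emph{stable} if $\ord Q(x)$ is constant on some $B_j$. If $Q$ is nonzero this constant is finite, because $Q$ cannot vanish on a ball.

\emph{Case 1: every polynomial is stable.} This includes $m=0$. By $(i)$, some nonzero polynomial $\sum_iQ_i(X)Y^i$ vanishes on the graph of $f$. For large $j$, each nonzero $Q_i$ has a constant order $e_i$ on $B_j$. If $x\in B_j$ and $f(x)\ne0$, two of the terms $Q_i(x)f(x)^i$ have the same order. So $\ord f(x)$ is one of the finitely many numbers $(e_i-e_{i'})/(i'-i)$. For large $j$, $a_j$ is not among them, and $\ord f<a_j$ on all of $B_j$.

\emph{Case 2: some polynomial is not stable.} Let $Q$ be one of least total degree. Its first partial derivatives have constant orders on some $B_{j_0}$. Let $e$ be the largest of these orders. It is finite, and we may assume that it is the order of $\partial_mQ$.

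For $x\in B_{j_0}$, the polynomial $\xi\mapsto\partial_iQ(x+t^{a_{j_0}}\xi)$ has order at most $e$ at every $\xi\in\R^m$. By interpolation, so do its coefficients. Therefore $\ord\partial^\alpha Q(x)\le e-(|\alpha|-1)a_{j_0}$ for $|\alpha|\ge1$. If $j>j_0$ and $x\neq x+h$ both lie in $B_j$, Taylor's formula gives
\begin{equation}\label{taylor}
\ord\big(Q(x+h)-Q(x)-\nabla Q(x)\cdot h\big)<e+\ord h.
\end{equation}
It follows that $\ord Q\le e+a_j$ on $B_j$, for otherwise $\ord Q$ would be constant on $B_j$.

Write $x=(x',y)$ with $y\in\K$, and let $B'_j$ be the projection of $B_j$ on the first $m-1$ coordinates. Let $(x',y)\in B_j$ with $j>j_0$. By \eqref{taylor}, $Q(x',\cdot)$ takes opposite signs at $y\pm Ct^{a_j}$ for large real $C$. So it has a root $\varphi(x')$ with $(x',\varphi(x'))\in B_j$. By \eqref{taylor} again, this is its only root in $B_{j_0+1}$. It is thus the root closest to the last coordinate of $x_{j_0+1}$, so that $\varphi$ extends to a semi-algebraic function on $\K^{m-1}$.

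Suppose that the coefficients of $Q$ lie in $\K_{M'}$ and that $(x',y)\in B_j\cap\K_{M'}^m$. We claim that $\varphi(x')\in\K_{M'}$. If not, cut its expansion before the first exponent outside $\Z/M'$. This gives $\varphi(x')=y_0+h$ with $y_0\in\K_{M'}$ and $\ord h\notin\Z/M'$. The leading term of $h$ also appears in $\varphi(x')-y$, so $\ord h\le a_j$ and $(x',y_0)\in B_j$. Now \eqref{taylor} gives $\ord Q(x',y_0)=e+\ord h$. But $\ord Q(x',y_0)$ and $e=\ord\partial_mQ(x',y_0)$ both lie in $\Z/M'$, a contradiction.

Apply the induction hypothesis to the balls $B_j'$ and the function $x'\mapsto f(x',\varphi(x'))$, and enlarge $M$ so that $\K_M$ contains the coefficients of $Q$. If $B_j$ meets $\K_{M'}^m$, we obtain $x'\in B_j'\cap\K_{M'}^{m-1}$ with $\ord f(x',\varphi(x'))<a_j$. By the claim, $(x',\varphi(x'))$ is the required point.
\end{proof}

\paragraph{Proof of Proposition \ref{puiseux}.}
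Set $\delta(P):=R_t(P-tP')-P$ and $P_0:=0$. By \eqref{move}, $\ord\delta(P_0)\le1$. Suppose that $P_j$ has been constructed and that $a_j:=\ord\delta(P_j)$ lies in $(0,1]$. The map
\[ F(c):=\lim_{t\to\infty}t^{-a_j}\big(R_t(P_j-tP_j'+ct^{a_j})-P_j\big) \]
is well defined and nonexpansive on $\R^n$. Since $0\le1-a_j<1$, there is a $c$ with $c=F((1-a_j)c)$. Then $P_{j+1}:=P_j+ct^{a_j}$ satisfies $\ord\delta(P_{j+1})<a_j$. We must show that $\ord\delta(P_j)\le0$ for some $j$.

Assume the contrary. Set $x_j:=(P_j-tP_j',P_j)\in\K^{2n}$ and $f(b,y):=\|R_t(b)-y\|$. The function $f$ is $2$-Lipschitz, $\ord f(x_j)=a_j$, and $\ord(x_{j+1}-x_j)\le a_j$. So Lemma~\ref{ramif} applies. Choose a multiple $M'$ of $M$ with $x_{j_1}\in\K_{M'}^{2n}$.

Suppose that $j\ge j_1$ and $x_j\in\K_{M'}^{2n}$. The lemma gives $x\in B_j\cap\K_{M'}^{2n}$ with $\ord f(x)<a_j$. As $f$ is Lipschitz, $\ord(x-x_j)=a_j$. Hence $a_j\in\Z/M'$ and $x_{j+1}\in\K_{M'}^{2n}$. By induction, the decreasing sequence $(a_j)_{j\ge j_1}$ stays in the finite set $(0,1]\cap\Z/M'$, which is absurd. \hfill$\blacksquare$

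\section{The iterated logarithms}\label{logs}
In this section we construct a quasi-orbit. Let $P$ be given by Proposition~\ref{puiseux}, and set
\[ \Psi_t(b):=R_t\big(P(t)-tP'(t)+b\big)-P(t),\qquad \widehat\Psi(b):=\lim_{t\to\infty}\Psi_t(b). \]
The limit exists because $\Psi_t(b)$ is bounded and semi-algebraic in $t$. The maps $\Psi_t$ are nonexpansive, so the convergence is locally uniform. By $(i)$, $\widehat\Psi$ is again an operator. We prove two properties:
\begin{enumerate}
\item The operator $\widehat\Psi$ governs the remainder, in the time variable $\log t$.
\item It is affine in more directions than $\Psi$, unless $\Psi$ has an invariant half-line.
\end{enumerate}

\begin{lemma}\label{transfer}
If $u$ is a quasi-orbit of $\widehat\Psi$, then $\Psi$ has a quasi-orbit $w$ such that $w(t)=P(t)+u(\log t)+O(1)$.
\end{lemma}
\begin{proof}
Let $\rho(t)$ be the supremum of the $\rho\in(0,t]$ such that $\|\Psi_t-\widehat\Psi\|\le1/\rho$ on the ball of radius $\rho$ centered at $0$. This function is semi-algebraic and tends to infinity. So it eventually exceeds $t^\gamma$ for some $\gamma>0$.

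Below, $u$, its derivatives, and the integrable germ $e:=u'+u-\widehat\Psi(u)$ are evaluated at $\log t$. Since $u=O(\log t)$, the germ $\eta:=\Psi_t(u)-\widehat\Psi(u)$ is $O(t^{-\gamma})$. Set
\[ w:=R_t(P-tP'+u)=P+u+u'-e+\eta. \]
Then $w-P-u$ is bounded. The equation of the resolvent gives $tA(w)=-tP'-u'+e-\eta$. Therefore
\[ w'+A(w)=\frac{e+u''-e'}{t}+\eta'-\frac{\eta}{t}. \]
The first term is integrable because $e$, $e'$ and $u''$ are integrable in the variable $\log t$. The other two are integrable as well.
\end{proof}

Let $L(\Psi)$ be the set of $c\in\R^n$ for which there is a vector $Bc$ such that
\[ A(y+hc)=A(y)+hBc\qquad\forall y\in\R^n,\ \forall h\in\R. \]
This set is a linear subspace, and $B:L(\Psi)\to\R^n$ is linear.

\begin{lemma}\label{dimension}
Either $\dim L(\widehat\Psi)>\dim L(\Psi)$, or $\Psi$ has a quasi-orbit of the form $y+tc$ with $y,c\in\R^n$.
\end{lemma}
\begin{proof}
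Write $L=L(\Psi)$. We first show that
\begin{equation}\label{jordan}
\ker B\cap B(L)=\{0\}.
\end{equation}
As $R_t$ is nonexpansive, $\|c\|\le\|c+tBc\|$ for $c\in L$ and $t>0$. If $Bc\in\ker B$, apply this to $c-tBc$. We get $\|c-tBc\|\le\|c\|$ for all $t>0$, so $Bc=0$.

\emph{Graphs and their symmetries.} By the equation of the resolvent,
\[ \Gamma_t:=\big\{\big(y-P(t),\,t(A(y)+P'(t))\big):y\in\R^n\big\}=\big\{\big(\Psi_t(b),\,b-\Psi_t(b)\big):b\in\R^n\big\}. \]
Hence the limits of points of $\Gamma_t$, as $t\to\infty$, are exactly the points of
\[ \Gamma:=\big\{\big(\widehat\Psi(b),\,b-\widehat\Psi(b)\big):b\in\R^n\big\}. \]
Call $(c_1,c_2)\in\R^{2n}$ a \emph{symmetry} if $\Gamma+\R(c_1,c_2)\subset\Gamma$. In that case $\widehat\Psi(b+h(c_1+c_2))=\widehat\Psi(b)+hc_1$ for all $b$ and $h$. So $(c_1,c_2)\mapsto c_1+c_2$ maps the vector space of symmetries injectively into $L(\widehat\Psi)$.

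The set $\Gamma_t$ is invariant under translation by $\Lambda_t:=\{(c,tBc):c\in L\}$. Every vector of $\Lambda:=\ker B\times B(L)$ is a limit of vectors of $\Lambda_t$, and is therefore a symmetry. Note that $\dim\Lambda=\dim L$. Let $\nu(t)$ be the component of $(tP'(t),-t^2P''(t))$ orthogonal to $\Lambda_t$. It is semi-algebraic in $t$.

\emph{Case 1: $\nu$ is unbounded.} Then $\nu(t)=t^a(\nu_\infty+o(1))$ with $a>0$ and $\nu_\infty\neq0$, and $\nu_\infty$ is orthogonal to $\Lambda$. We show that $\nu_\infty$ is a symmetry, which gives the first alternative.

Fix $\gamma\in\Gamma$ and $h\in\R$. Set $\tau:=t(1+ht^{-a})$, and choose points $\gamma_\tau\in\Gamma_\tau$ that tend to $\gamma$. Let $D_s$ be the map $(c_1,c_2)\mapsto(c_1,sc_2)$. The point of $\Gamma_t$ with the same parameter $y$ as $\gamma_\tau$ is
\[ D_{t/\tau}\gamma_\tau+\int_t^\tau D_{t/\sigma}\big(\sigma P'(\sigma),-\sigma^2P''(\sigma)\big)\frac{d\sigma}{\sigma}. \]
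Since $D_{t/\sigma}\Lambda_\sigma=\Lambda_t$, the point
\[ D_{t/\tau}\gamma_\tau+\int_t^\tau D_{t/\sigma}\,\nu(\sigma)\frac{d\sigma}{\sigma} \]
also lies in $\Gamma_t$. It tends to $\gamma+h\nu_\infty$, which thus lies in $\Gamma$.

\emph{Case 2: $\nu$ is bounded.} Write $P=\sum_ac_at^a$. There are vectors $c(t)\in L$ such that
\[ \sum\nolimits_a a\,c_at^a=c(t)+O(1),\qquad \sum\nolimits_a a(1-a)\,c_at^a=tBc(t)+O(1). \]
The first relation shows that every $c_a$ lies in $L$. The second shows that $c_a\in B(L)$ for $a<1$, and that $Bc(t)$ is bounded. Applying $B$ to the first relation then gives $Bc_a=0$ for all $a$. By \eqref{jordan}, $P=ct$ for some $c\in\ker B$.

Consequently $A(P(t)+\Psi_t(0))=A(\Psi_t(0))$, and the equation of the resolvent reads $t\big(A(\Psi_t(0))+c\big)=-\Psi_t(0)$. In the limit, $y:=\widehat\Psi(0)$ satisfies $A(y)+c=0$. So $w=y+tc$ solves $w'+A(w)=0$.
\end{proof}

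\begin{proposition}\label{quasi}
Let $m=n-\dim L(\Psi)$. Then $\Psi$ has a quasi-orbit
\[ w=P_0(\ell_0)+P_1(\ell_1)+\dots+P_m(\ell_m)+O(1), \]
where the $P_r$ are Puiseux polynomials and $P_m$ is linear, possibly zero.
\end{proposition}
\begin{proof}
Use induction on $m$. If the second alternative of Lemma~\ref{dimension} holds, we are done, and it must hold when $m=0$. Otherwise, apply the induction hypothesis to $\widehat\Psi$ and then Lemma~\ref{transfer}.
\end{proof}

\section{The periodic term}\label{periodic}
In this section we complete the proof of Theorem 1. Fix an operator $\Psi$, a quasi-orbit $w$ and a vector $u\in\R^n$. The sequence $u_N:=\Psi^N(u)-w(N)$ is bounded by \eqref{bounded}.

\begin{proposition}\label{conv}
The sequence $(u_N)$ converges along each residue class modulo $p$.
\end{proposition}

This does not follow at once from $(iv)$, because the map that sends $u_N$ to $u_{N+1}$ depends on $N$ and may converge slowly. We use $(iv)$ twice: first to remove the fast oscillations, then to exclude slow ones.

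\begin{lemma}\label{fast}
$u_{N+p}-u_N\to0$.
\end{lemma}
\begin{proof}
The maps $F_t(y):=\Psi(w(t)+y)-w(t)-w'(t)$ are nonexpansive, and $F_t(0)\to0$. By $(iii)$ they converge, locally uniformly, to a nonexpansive map $F$. Since $u_{N+1}=F(u_N)+o(1)$, $F$ maps the compact set of accumulation points of $(u_N)$ onto itself. By $(iv)$, $F^p$ is the identity on this set. So $u_{N+p}=F^p(u_N)+o(1)=u_N+o(1)$.
\end{proof}

\paragraph{Notation.} From now on, $N$ runs over the large integers of one residue class, and $\Omega$ is the set of accumulation points of $(u_N)$ along it. Set
\[ G_t(y):=\Psi^p(w(t)+y)-w(t)-p\,w'(t). \]
Then $u_{N+p}-G_N(u_N)$ is summable. For $\xi\in\Omega$, the germ $G_t(\xi)-\xi$ tends to $0$ along a sequence by Lemma~\ref{fast}, hence it tends to $0$.

For $\kappa>0$, let $Z_\kappa$ be the resolvent of $G_t$ with $T=1/\kappa$. We compute it for each $t$, so that it acts on $\F^n$ when $\kappa\in\F$. It is nonexpansive, and $y=Z_\kappa(b)$ satisfies
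\begin{equation}\label{Z}
G_t(y)-y=\kappa(y-b),\qquad \|y-b\|\le\|G_t(b)-b\|/\kappa.
\end{equation}
If $y\in\F^n$ is bounded, then $y(N+p)-y(N)$ is summable. Writing $\eta_N$ for nonnegative summable sequences, we get
\begin{equation}\label{explicit}
\|u_{N+p}-y(N+p)\|\le\|u_N-y(N)\|+\|G_N(y(N))-y(N)\|+\eta_N.
\end{equation}
Suppose moreover that $y=Z_\kappa(b)$, with $\kappa$ and $b$ bounded. At $t=N$, the vector $(1+\kappa)(u_{N+p}-y)$ equals $G_N(u_N)-G_N(y)+\kappa(u_{N+p}-b)$ up to a summable term. Hence
\begin{equation}\label{implicit}
(1+\kappa(N))\,\|u_{N+p}-y(N+p)\|\le\|u_N-y(N)\|+\kappa(N)\,\|u_{N+p}-b(N+p)\|+\eta_N.
\end{equation}

For $\xi\in\Omega$ and real $\ep>0$, define for each $t$ the \emph{threshold}
\[ \kappa_{\xi,\ep}:=\sup\{\kappa>0:\|Z_\kappa(\xi)-\xi\|\ge\ep\}, \]
with $\sup\emptyset=0$. This germ lies in $\F$, and it tends to $0$ by \eqref{Z}.

\begin{lemma}\label{threshold}
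If $(u_N)$ does not converge, there is a non-integrable threshold $\kappa=\kappa_{\xi^*,\ep^*}$ such that every threshold is $O(\kappa)$.
\end{lemma}
\begin{proof}
The thresholds form a semi-algebraic family of functions of $(\ell_0,\dots,\ell_r)$, for a fixed $r$. By $(i)$, each is a root of a nonzero polynomial in $(\ell_0,\dots,\ell_r,Y)$ of uniformly bounded degree. For a nonzero threshold, two monomials of this polynomial, with different powers of $Y$, must have the same order. So the thresholds have only finitely many orders of growth, and one of them is the largest.

Suppose that all thresholds are integrable. Take $\xi\in\Omega$, $\ep>0$ and $y=Z_{\kappa_{\xi,\ep}+t^{-2}}(\xi)$. Then $\|y-\xi\|<\ep$, and $G_t(y)-y$ is integrable. As $u_N$ comes back arbitrarily close to $\xi$, \eqref{explicit} gives $\limsup\|u_N-\xi\|\le2\ep$. Thus $u_N\to\xi$.
\end{proof}

Assume that $(u_N)$ does not converge, and fix this $\kappa$. Define a clock by $\theta(N+p)=\theta(N)+\kappa(N)$. It tends to infinity, and its increments tend to $0$. The next lemma shows that, on this clock, $(u_N)$ follows a semigroup. The estimate in its proof is that of Crandall and Liggett \cite{CL}, in the form given by Kobayashi \cite{kob}.

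\begin{lemma}\label{track}
For each $\tau\ge0$ there is a nonexpansive map $S_\tau:\Omega\to\Omega$, with $S_0=\Id$, that has the following property. If $N_i\le N_i'$ tend to infinity, $u_{N_i}\to\xi$ and $\theta(N_i')-\theta(N_i)\to\tau$, then $u_{N_i'}\to S_\tau(\xi)$.
\end{lemma}
\begin{proof}
Every $\xi\in\Omega$ admits such sequences. Fix them, and fix $\ep>0$. Choose a real $C$ with $C\kappa>\kappa_{\xi,\ep}$, and set $y:=Z_{C\kappa}(\xi)$ and $K:=C\ep$. Then $\|y-\xi\|\le\ep$ and $\|G_t(y)-y\|\le K\kappa$. For $N\ge N_i$ write $\sigma=\theta(N)-\theta(N_i)$. By \eqref{explicit},
\begin{equation}\label{edge1}
\|u_N-\xi\|\le2\ep+K\sigma+\delta_i\qquad\forall N\ge N_i,
\end{equation}
where $\|u_{N_i}-\xi\|\le\delta_i\to0$. This settles the case $\tau=0$.

Let $\tau>0$. Fix an integer $m\ge1$, set $h:=\tau/m$, and let $y_s:=(Z_{\kappa/h})^s(\xi)$ for $0\le s\le m$. By \eqref{Z}, $\|Z_{\kappa/h}(y)-y\|\le Kh$. By nonexpansiveness,
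\begin{equation}\label{edge2}
\|y_s-\xi\|\le2\ep+Ksh.
\end{equation}
So $y_m$ has a limit $S_{\tau,m}(\xi)$, which is a nonexpansive function of $\xi$.

Set $\phi_s(N):=\|u_N-y_s(N)\|$ and $k:=\kappa(N)/h$, and take $i$ so large that $k\le1$ for $N\ge N_i$. By \eqref{implicit},
\[ (1+k)\,\phi_s(N+p)\le\phi_s(N)+k\,\phi_{s-1}(N+p)+\eta_N\qquad(1\le s\le m). \]
The function $U(s,\sigma):=(sh-\sigma)^2+2h\sigma$ satisfies the identity
\[ U(s,\sigma)+k\,U(s-1,\sigma+kh)=(1+k)\,U(s,\sigma+kh)-k(1-k)h^2. \]
By concavity of the square root, induction on $s$ and $N$ now yields
\[ \phi_s(N)\le2\ep+K\sqrt{U(s,\sigma)}+\delta_i+\sum_{N_i\le N'<N}\eta_{N'}. \]
The initial cases $s=0$ and $N=N_i$ are \eqref{edge1} and \eqref{edge2}. Take $s=m$ and $N=N_i'$. Every accumulation point $\xi'$ of $(u_{N_i'})$ then satisfies
\[ \|\xi'-S_{\tau,m}(\xi)\|\le2\ep+K\tau\sqrt{2/m}. \]
Let $m\to\infty$ and then $\ep\to0$. We obtain $\xi'=\lim_mS_{\tau,m}(\xi)$, and this limit defines $S_\tau(\xi)$.
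\end{proof}

\paragraph{Proof of Proposition \ref{conv}.}
Assume that $(u_N)$ does not converge. Lemma~\ref{track} gives $S_{\tau+\tau'}=S_\tau\circ S_{\tau'}$. It also shows that $S_\tau$ is onto: given $u_{N_i'}\to\xi'$, go back $\tau$ units on the clock and extract a convergent subsequence. By $(iv)$,
\[ S_\tau=(S_{\tau/p})^p=\Id\qquad\forall\tau\ge0. \]
Choose $N_i\le N_i'$ with $u_{N_i}\to\xi^*$ and $\theta(N_i')-\theta(N_i)\to1$. By Lemma~\ref{track} and compactness, $\|u_N-\xi^*\|\to0$ uniformly over $N_i\le N\le N_i'$.

Let $y:=Z_\kappa(\xi^*)$. By the definition of the threshold and continuity, $\|y-\xi^*\|=\ep^*$. So $\|u_N-y(N)\|\to\ep^*$ uniformly over the same range. Sum \eqref{implicit}, with $b=\xi^*$, over $N_i\le N<N_i'$, and let $i\to\infty$. The result is $\ep^*\le0$, a contradiction. \hfill$\blacksquare$

\paragraph{Proof of Theorem 1.}
For a Shapley operator, $L(\Psi)$ contains the constant vectors. Proposition~\ref{quasi} therefore gives a quasi-orbit $w=E+O(1)$, with $E$ of the stated form. The bounded germ $w-E$ converges. By Proposition~\ref{conv}, $V_N-E(N)$ converges along each residue class modulo $p$. \hfill$\blacksquare$

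\section{A formula for the terms}\label{formula}
In this section we prove Theorem 2. We keep its notation, and let $w=E+O(1)$ be a quasi-orbit. Thus $w=H+c\mu+f$ with $f=o(\mu)$.

\begin{lemma}\label{compare}
Let $\alpha>0$ be real and $T=\alpha\mu/\mu'$. Then
\[ \|R_T(H-TH')-H-c\mu\|\le|1-\alpha|\,\|c\|\,\mu+o(\mu). \]
\end{lemma}
\begin{proof}
Set $e:=w'+A(w)$, so that $w=R_T(w-Tw'+Te)$. By l'H\^opital's rule and $(iii)$, $f'=o(\mu')$. Also $e=o(\mu')$, because $e$ is integrable and $\mu'$ is not. Hence
\[ w-Tw'+Te=H-TH'+(1-\alpha)c\mu+o(\mu). \]
The claim follows since $R_T$ is nonexpansive.
\end{proof}

The next lemma is the argument behind the degree bounds of \cite{OB}.

\begin{lemma}\label{minor}
For all real $T>0$ and $b\in\R^n$, some minor of $W^k_{T,b}(z)$ is a nonzero polynomial in $z$, of degree at most $d$, that vanishes at $R_T(b)^k$.
\end{lemma}
\begin{proof}
For $z\ne R_T(b)^k$, the value of $W^k_{T,b}(z)$ is nonzero by $(v)$. So the submatrix given by $(vi)$ has a nonzero determinant at $z$. One submatrix serves along a sequence $z\to R_T(b)^k$. Along this sequence the value tends to $0$ and the cofactors stay bounded, so the determinant tends to $0$. The submatrix has at most $d$ rows, and its entries are affine in $z$.
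\end{proof}

\paragraph{Proof of Theorem 2.}
With $\alpha=1$, Lemma~\ref{compare} gives $R_T(b)=H+c\mu+o(\mu)$. Together with $(v)$, this proves (a).

For (b), take $\alpha=a$, so that $T=\ell_0\cdots\ell_r$, and set $b=H-TH'$. By Lemma~\ref{compare}, $\|R_T(b)-H\|/\mu$ has a limit between $a\|c\|$ and $(2-a)\|c\|$. So $Y:=R_T(b)^k-H^k$ has the order of $\mu$ for some $k$.

One of the minors of Lemma~\ref{minor} serves along a sequence $t\to\infty$, hence for all large $t$ by $(iii)$. Substituting $z=H^k+Y$ gives a nontrivial relation $\sum_{i\le d}Q_iY^i=0$. Each $Q_i$ is a polynomial in $T$, $H$ and $H'$, and so a finite sum of monomials in the $\ell_j$ with exponents in $\Z/M$. Two nonzero terms $Q_iY^i$ and $Q_{i+s}Y^{i+s}$ must have the same order. Therefore $sa\in\Z/M$, with $1\le s\le d$. \hfill$\blacksquare$

\section{A game with $n-1$ iterated logarithms}\label{example}
In this section we prove Theorem 3. The game uses a chain of ever rarer actions, as in the patience lower bounds of Hansen, Kouck\'y and Miltersen \cite{HKM}.

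\paragraph{The game.} The states are $0,\dots,n-1$. State $0$ is absorbing, with reward $0$. At a state $r\ge1$, the players choose $i,j\in\{0,\dots,r\}$; actions can be duplicated to make the action sets independent of the state. At this state, set $m_0=1$, $m_r=2$, and $m_j=3$ for $0<j<r$. The reward is $m_j+1$ if $i=j<r$, and $m_j$ otherwise. The game moves to state $i$ if $j=i+1$, and stays at $r$ otherwise.

\paragraph{Proof of Theorem 3.}
By \eqref{bounded}, it suffices to show that
\[ w^0:=0,\qquad w^r:=\ell_0+2(\ell_1+\dots+\ell_{r-1})+\ell_r\quad(r\ge1) \]
is a quasi-orbit. Fix $r\ge1$. For $i<r$, set $\alpha_i:=w^r-w^i$, so that $\alpha_i=\ell_i+O(\ell_{i+1})$. Then $\Psi(w)^r-w^r$ is the value of the matrix with entries
\[ m_j+\mathbf 1_{\{i=j<r\}}-\alpha_i\mathbf 1_{\{j=i+1\}}. \]
Let Player 2 choose $j$ with probability proportional to $\pi_j:=1/(\alpha_0\cdots\alpha_{j-1})$, where $\pi_0=1$. Every row then yields
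\[ \omega:=\frac{\sum_jm_j\pi_j}{\sum_j\pi_j}=1+\sum_{j=1}^r(m_j-1)\pi_j+O(t^{-2}). \]
For Player 1, set $x_{r-1}:=(m_r-\omega)/\alpha_{r-1}$, and then $x_{j-1}:=(m_j-\omega+x_j)/\alpha_{j-1}$ for $j=r-1,\dots,1$. For large $t$ these numbers are positive and small, so the remaining mass can be put on row $r$. Every column $j\ge1$ yields $\omega$ by construction. So does column $0$, since the average of the columns with weights $\pi_j$ is $\omega$. Hence the value is $\omega$.

Finally, $\ell_j'=1/(\ell_0\cdots\ell_{j-1})$, so that $\pi_j=\ell_j'+O(\ell_j'\,\ell_j/\ell_{j-1})$. This error is integrable, because $\ell_{j-1}=e^{\ell_j}$. As $(w^r)'=1+\sum_{j=1}^r(m_j-1)\ell_j'$, the difference $\omega-(w^r)'$ is integrable. \hfill$\blacksquare$

\section{An algorithm}\label{algo}
Theorem 2 computes the expansion one term at a time.

\medskip
\noindent\textbf{Input.} A stochastic game with rational data.\\
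\textbf{Output.} The sum $E$ of Theorem 1.
\begin{enumerate}
\item Set $H:=0$ and $M:=1$.
\item List, by decreasing order of growth, the scales $\ell_r^{\,a}$ that grow more slowly than every term of $H$ and satisfy $r\le n-1$ and $a\in\Z/(Ms)$ for some $s\le d$.
\item For each scale $\mu$ of the list in turn, compute $c$ by Theorem 2(a). As soon as $c\neq0$, replace $H$ by $H+c\mu$ and $M$ by $Ms$, and go to Step 2.
\item If every $c$ is zero, return $H$.
\end{enumerate}
By Theorem 2(b), the next term of $E$, if there is one, is on the list. The output is therefore correct, and the algorithm stops by Theorem 1.

Step 3 is effective. The sign of a polynomial in $\ell_0(t),\dots,\ell_{n-1}(t)$ for large $t$ is that of its leading coefficient in lexicographic order. So in Theorem 2(a) the $\ell_r$ may be treated as independent variables, each sufficiently large given the following ones. The condition defining $c^k$ then becomes a first-order formula over the real algebraic numbers. In particular, the coefficients of $E$ are algebraic.

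\section{Remarks and extensions}\label{remarks}
\subsection{Fractional powers of logarithms}
Take the game of Section~\ref{example} with $n=2$. Add an absorbing state $2$ with reward $1$, and a state $3$ where each player has actions $0$ and $1$. At state $3$:
\begin{itemize}
\item the pair $(0,0)$ pays $1$ and leads to state $1$;
\item the pairs $(0,1)$ and $(1,0)$ pay $1$ and lead to state $2$;
\item the pair $(1,1)$ pays $2$ and leaves the state unchanged.
\end{itemize}
For $w=(0,\,t+\ell_1,\,t,\,t+z)$ with $0<z<\ell_1$, we have
\[ \Psi(w)^3-w^3=1+\frac{\ell_1-z-z^2}{\ell_1+z+1}. \]
Let $z_0$ be the positive root of $z^2+z=\ell_1$. The fraction equals $z_0'$ for some $z\in\F$ with $z=z_0+o(1)$. Since $(z-z_0)'$ is integrable, $w$ is a quasi-orbit. Hence $V_N^3=N+\sqrt{\log N}+O(1)$.

\subsection{Other operators}
Propositions~\ref{quasi} and~\ref{conv} apply to every semi-algebraic map that is nonexpansive for the sup norm, and to every starting point. So Theorem 1 holds for all such maps, with $n-\dim L(\Psi)$ in place of $n-1$. This covers games with compact semi-algebraic action sets and polynomial rewards and transitions, whose operators are semi-algebraic by \cite{BGV}. Adding a terminal payoff changes only the sequence $(\beta_N)$. The bound on the number of logarithms is analogous to Rosenlicht's bound on the rank of a Hardy field \cite{ros2}, which we did not use.

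\subsection{What remains open}
Our proofs give no bound on the number of terms of $E$ as a function of $n$, $|I|$ and $|J|$, and hence no bound on the running time of the algorithm. They also give neither a formula for $(\beta_N)$ nor a rate for the term $o(1)$.

\begin{thebibliography}{99}
\bibitem{AGH} M. Akian, S. Gaubert and A. Hochart. Ergodicity conditions for zero-sum games. \emph{Discrete Contin. Dyn. Syst.} 35 (2015), 3901--3931.
\bibitem{ACSS} A. Asadi, K. Chatterjee, R. Saona and J. Svoboda. Concurrent stochastic games with stateful-discounted and parity objectives: complexity and algorithms. arXiv:2405.02486, 2024.
\bibitem{AOB} L. Attia and M. Oliu-Barton. A formula for the value of a stochastic game. \emph{Proc. Natl. Acad. Sci. USA} 116 (2019), 26435--26443.
\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy. \emph{Algorithms in Real Algebraic Geometry}, 2nd ed. Springer, 2006.
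\bibitem{BK1} T. Bewley and E. Kohlberg. The asymptotic theory of stochastic games. \emph{Math. Oper. Res.} 1 (1976), 197--208.
\bibitem{BK2} T. Bewley and E. Kohlberg. The asymptotic solution of a recursion equation occurring in stochastic games. \emph{Math. Oper. Res.} 1 (1976), 321--336.
\bibitem{BGV} J. Bolte, S. Gaubert and G. Vigeral. Definable zero-sum stochastic games. \emph{Math. Oper. Res.} 40 (2015), 171--191.
\bibitem{brown} B. W. Brown. On the iterative method of dynamic programming on a finite space discrete time Markov process. \emph{Ann. Math. Statist.} 36 (1965), 1279--1285.
\bibitem{CL} M. G. Crandall and T. M. Liggett. Generation of semi-groups of nonlinear transformations on general Banach spaces. \emph{Amer. J. Math.} 93 (1971), 265--298.
\bibitem{HKM} K. A. Hansen, M. Kouck\'y and P. B. Miltersen. Winning concurrent reachability games requires doubly-exponential patience. \emph{Proc. LICS}, 2009.
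\bibitem{kap} I. Kaplansky. Maximal fields with valuations. \emph{Duke Math. J.} 9 (1942), 303--321.
\bibitem{kob} Y. Kobayashi. Difference approximation of Cauchy problems for quasi-dissipative operators and generation of nonlinear semigroups. \emph{J. Math. Soc. Japan} 27 (1975), 640--665.
\bibitem{koh} E. Kohlberg. Invariant half-lines of nonexpansive piecewise-linear transformations. \emph{Math. Oper. Res.} 5 (1980), 366--372.
\bibitem{LN} B. Lemmens and R. Nussbaum. \emph{Nonlinear Perron--Frobenius Theory}. Cambridge University Press, 2012.
\bibitem{MN} J.-F. Mertens and A. Neyman. Stochastic games. \emph{Internat. J. Game Theory} 10 (1981), 53--66.
\bibitem{mil} P. B. Miltersen. Existence and computation of monomial families of near-optimal strategies for recursive games. arXiv:2608.08017, 2026.
\bibitem{OB} M. Oliu-Barton. New algorithms for solving zero-sum stochastic games. \emph{Math. Oper. Res.} 46 (2021), 255--267.
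\bibitem{ros1} M. Rosenlicht. Hardy fields. \emph{J. Math. Anal. Appl.} 93 (1983), 297--311.
\bibitem{ros2} M. Rosenlicht. The rank of a Hardy field. \emph{Trans. Amer. Math. Soc.} 280 (1983), 659--671.
\bibitem{SF} P. J. Schweitzer and A. Federgruen. The asymptotic behavior of undiscounted value iteration in Markov decision problems. \emph{Math. Oper. Res.} 2 (1977), 360--381.
\bibitem{shapley} L. S. Shapley. Stochastic games. \emph{Proc. Natl. Acad. Sci. USA} 39 (1953), 1095--1100.
\bibitem{SS} L. S. Shapley and R. N. Snow. Basic solutions of discrete games. In \emph{Contributions to the Theory of Games I}, 27--35. Princeton University Press, 1950.
\bibitem{zil} B. Ziliotto. A Tauberian theorem for nonexpansive operators and applications to zero-sum stochastic games. \emph{Math. Oper. Res.} 41 (2016), 1522--1534.
\end{thebibliography}

\end{document}
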